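\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}

\title{Cantor spectrum for Landau Hamiltonians with weak, cosine-like periodic potentials at every irrational flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
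We prove that a weak periodic potential splits a Landau level of the magnetic Schr\"odinger operator on $L^2(\R^2)$ into a Cantor set whenever the flux through a unit cell is irrational. The result covers sums of two cosines, including the square-symmetric one, and their small periodic perturbations. It requires no symmetry and no arithmetic condition. We obtain it by showing that the Cantor spectrum of Harper's operator survives all small analytic perturbations in the irrational rotation algebra.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Fix $B>0$ and a lattice $\Gamma\subset\R^2$, and let $k_1,k_2$ be a basis of the dual lattice $\Gamma^*=\{k:k\cdot\Gamma\subset2\pi\Z\}$. We consider the operator
\begin{equation}\label{eq:H}
H=H_0+\lambda V,\qquad H_0=\left(-i\partial_1+\tfrac B2x_2\right)^2+\left(-i\partial_2-\tfrac B2x_1\right)^2
\end{equation}
on $L^2(\R^2)$. The potential is real and periodic, with
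\[
V(x)=\sum_{k\in\Gamma^*}v_ke^{ik\cdot x},\qquad |V|:=\sum_k|v_k|<\infty .
\]
Every periodic $C^2$ function is of this form.

The spectrum of $H_0$ consists of the Landau levels $E_j=(2j+1)B$, $j\ge0$. For small $\lambda$, the level $E_j$ broadens into the set
\[
\Sigma_j:=\spec(H)\cap[E_j-B,E_j+B].
\]
Its structure depends on the flux $\Phi=B\,\mathrm{area}(\R^2/\Gamma)/2\pi$. For rational $\Phi$ it is a finite union of bands. For irrational $\Phi$, the work of Azbel \cite{Az} and Hofstadter \cite{Ho} predicts a Cantor set, that is, a nonempty compact set with no interior and no isolated points. This prediction is a theorem for Harper's lattice approximation to $H$. We prove it for $H$ itself. Below, $\mathcal L_j$ is the $j$th Laguerre polynomial, so that $\mathcal L_0=1$.

\begin{mainthm}
Fix $j\ge0$.
\begin{enumerate}
\item Let $V_0=a\cos(k_1\cdot x)+b\cos(k_2\cdot x)$ with $ab\ne0$. Let $\fB\subset(0,\infty)$ be a compact set on which $\mathcal L_j(|k_i|^2/2B)\neq0$ for $i=1,2$. There is $\varepsilon_0>0$ such that $\Sigma_j$ is a Cantor set whenever
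\[
|V-V_0|\le\varepsilon_0,\qquad 0<\lambda\le\varepsilon_0,\qquad B\in\fB,\qquad\Phi\notin\mathbb Q .
\]
\item Let $k_1,k_2$ be orthogonal and of equal length, and let $V$ be any potential with $v_{k_1}v_{k_2}\ne0$. There is $B_0>0$, and for each compact $\fB\subset(0,B_0]$ there is $\lambda_0>0$, such that $\Sigma_j$ is a Cantor set whenever $0<\lambda\le\lambda_0$, $B\in\fB$ and $\Phi\notin\mathbb Q$.
\end{enumerate}
\end{mainthm}

The Main Theorem follows from a statement about the rotation algebra. Write $e(\theta)=e^{2\pi i\theta}$. For irrational $\alpha$, let $\fA$ be the $C^*$-algebra generated by two unitaries with $SZ=e(\alpha)ZS$. Let $\cA_{\mu,\kappa}\subset\fA$ be the Banach $*$-algebra of sums
\[
f=\sum_{m,n\in\Z}f_{mn}Z^mS^n,\qquad\|f\|_{\mu,\kappa}:=\sum_{m,n}|f_{mn}|e^{\mu|m|+\kappa|n|}<\infty .
\]

\begin{thm}\label{t:alg}
For every $\rho\ge1$ there are $\kappa,\eta>0$ with the following property. Let $\alpha$ be irrational, let $\rho^{-1}\le|a|,|b|\le\rho$, and put $\cD=\{E\in\C:|E|<8\rho\}$. Let $W:\cD\to\cA_{\kappa,\kappa}$ be holomorphic, with $W(E)^*=W(\bar E)$ and $\|W(E)\|_{\kappa,\kappa}\le\eta$, and set
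\[
h(E)=aS+\bar aS^{-1}+bZ+\bar bZ^{-1}-E+W(E).
\]
Then $\Sigma:=\{E\in\cD\cap\R: h(E)\text{ is not invertible in }\fA\}$ is a Cantor set.
\end{thm}

When $W$ is constant, $\Sigma$ is the spectrum of a magnetic tight-binding model on $\Z^2$ with weak hopping to arbitrarily distant neighbors. When $W=0$, it is the spectrum of the almost Mathieu operator. In that case the statement is the Ten Martini problem, whose solution was completed by Avila and Jitomirskaya \cite{AJ} after work including \cite{CEY,La,Pu}.

Cantor spectrum is also known for other nearest-neighbor quasiperiodic operators. We mention analytic potentials with positive Lyapunov exponent \cite{GS,HSY}, large $C^2$ cosine-like potentials \cite{WZ,FV}, the non-self-dual extended Harper model at Diophantine frequencies \cite{Han}, and the open class of Type I analytic potentials at all irrational frequencies \cite{GJY}. It holds as well for a quantum graph model of graphene \cite{BHJ}. All of these models come with an exact second-order difference equation. The operator \eqref{eq:H} does not.

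\subsection{What this paper accomplishes}

The closest earlier works are those of Helffer and Sj\"ostrand \cite{HS1,HS2}, Ge, Jitomirskaya and You \cite{GJY}, and Forman and VandenBoom \cite{FV}. Relative to these, in the same order, we
\begin{enumerate}
\item treat the continuum operator at every irrational flux and without symmetry;
\item allow perturbations of Harper's operator that involve both generators, have infinite range, and depend on the energy;
\item show that cosine-like structure opens gaps even when the operator has no nearest-neighbor form.
\end{enumerate}

\subsubsection{Reaching every irrational flux}

Helffer and Sj\"ostrand reduce magnetic Schr\"odinger operators to perturbations of Harper's operator. They obtain Cantor spectrum under a square symmetry assumption, when all partial quotients of the effective flux are large. Such fluxes form a set of measure zero. For typical flux and strongly anisotropic weak potentials, Dinaburg, Sinai and Soshnikov \cite{DSS} proved that the low Landau levels split into sets of positive measure, which leaves the existence of dense gaps undecided. To our knowledge, Cantor spectrum for \eqref{eq:H} was not previously known for any set of fluxes of positive measure.

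\subsubsection{Restoring a second-order equation}

The results of \cite{GJY} contain the case of Theorem \ref{t:alg} in which $W$ is a function of $Z$ alone. The perturbation produced by the other Landau levels is not of this kind, even when $V=V_0$. We remove its long-range part exactly, by a noncommutative version of Weierstrass preparation (Lemma \ref{l:prep}). Related reductions of long-range operators to a finite-dimensional center appear in \cite{GJY,LWYZ}.

\subsubsection{Opening gaps}

In \cite{FV}, gaps are traced to two facts, neither involving symmetry. First, the Rellich (eigenvalue) functions stay cosine-like as nonresonant sites are eliminated, so each energy is met by just one rising and one falling branch. Second, a second-order equation does not let these branches cross. We establish versions of both facts for $h$. In place of the induction on scales in \cite{FV}, we then work at complex phases, which is why no Diophantine condition is needed.

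Our results concern weak potentials and finitely many Landau levels at a time. They do not show that every labelled gap is open, and they do not cover three equally strong harmonics, as on a hexagonal lattice.

\subsection{Idea of the proof}

Eliminating the other Landau levels turns $H-E$ into an element $h(E)$ as in Theorem \ref{t:alg}. Lemma \ref{l:prep} replaces $h(E)$ by a Jacobi matrix, and hence by an $\mathrm{SL}(2)$ cocycle with Lyapunov exponent $L(E)$. The diagonal of this matrix is cosine-like: it has one zero in the phase for each of the two branches. As a result, the exponent has a single corner as the phase moves off the real axis in a given direction. For nonreal $E$, the stable and unstable directions are therefore holomorphic in the phase up to a distance of \emph{exactly}
\[
w(E)=L(E)-\chi(E),\qquad\chi\text{ harmonic}.
\]

Suppose $\Sigma$ contains an interval. After exchanging $S$ and $Z$ if necessary, $L$ vanishes on a subinterval. Kotani theory then continues the two invariant directions holomorphically through that subinterval. This is the analytic counterpart of two branches crossing without repulsion. By a Hartogs-type argument, the width of their strip of holomorphy is at least the Poisson average of $w$. But $L$ is zero on the subinterval and positive off the real axis, so this average is strictly larger than $w$. That is a contradiction.

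The combination of Kotani theory with Hartogs' theorem was used in \cite{AJ} to obtain analyticity in some strip. What we add is the comparison of that strip with its exact width. The formula for $w$ rests on Avila's global theory \cite{Av}, and its relation to the dual Lyapunov exponent is modelled on \cite{GJYZ}.

\subsubsection{Outline}

Section 2 constructs the cocycle. Section 3 proves the formula for $w$ and the duality between $S$ and $Z$. Section 4 proves Theorem \ref{t:alg}, and Section 5 deduces the Main Theorem. The form of Kotani theory that we need is proved in Appendix A.

\subsection{Notation and preliminaries}

We write $\T=\R/\Z$, and $\HH$ for the upper half-plane. The algebra $\fA$ is simple \cite[Chapter VI]{Da}, so invertibility in $\fA$ may be tested in any unital representation. We mostly use the representations $\pi_\theta$ on $\ell^2(\Z)$ given by
\[
(S\psi)_n=\psi_{n+1},\qquad(Z\psi)_n=e(\theta+n\alpha)\psi_n .
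\]
For real $|t|\le\mu$ and $|s|\le\kappa$, the map
\[
\sigma_{t,s}(f)=\sum e^{tm+sn}f_{mn}Z^mS^n
\]
is a unital homomorphism $\cA_{\mu,\kappa}\to\fA$. The automorphism $\mathcal F:Z\mapsto S,\ S\mapsto Z^{-1}$ of $\fA$ is an isometry of $\cA_{\kappa,\kappa}$ and satisfies $\mathcal F\sigma_{t,0}=\sigma_{0,t}\mathcal F$.

Let $A$ be a $1$-periodic holomorphic $\mathrm{SL}(2,\C)$-valued function on a horizontal strip. We put $A_t(\theta)=A(\theta-it/2\pi)$ and call $t$ the \emph{height}. The Lyapunov exponent
\[
L(A_t)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_t(\theta+(n-1)\alpha)\cdots A_t(\theta)\|\,d\theta
\]
is convex in $t$. The cocycle is \emph{uniformly hyperbolic} if it has a continuous invariant splitting into a uniformly expanded line and a uniformly contracted line. This is an open condition. Where it holds, the splitting is holomorphic in the phase and in holomorphic parameters, and $L$ is harmonic in those parameters.

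We quote two results.

\begin{thm}\label{t:global}
Let $\alpha$ be irrational.
\begin{enumerate}
\item The right derivative of $t\mapsto L(A_t)$ is an integer \cite{Av}.
\item If $L(A_{t_0})>0$, then $A_{t_0}$ is uniformly hyperbolic if and only if $L(A_t)$ is affine near $t_0$ \cite{Av}.
\item $L(A_0)$ is continuous in $A$ under uniform convergence on a strip about $\R$ \cite{BJ,AJS}.
\end{enumerate}
\end{thm}

\begin{thm}[Sacker--Sell \cite{SS}]\label{t:SS}
Suppose a continuous $\mathrm{GL}(2,\C)$ cocycle over an irrational rotation has no nonzero bounded two-sided orbit. Then $\T\times\C^2$ is the sum of two continuous invariant subbundles, one uniformly contracted and one uniformly expanded. Either may have rank zero.
\end{thm}

We also use the following elementary fact, proved in Appendix B.

\begin{lem}\label{l:affine}
Let $\Pi$ be a $1$-periodic holomorphic family of rank-one projections on a strip, with $A(z)\Pi(z)=\Pi(z+\alpha)A(z)$. Then on that strip $L(A_t)$ is the absolute value of an affine function of $t$.
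\end{lem}

\section{Reduction to a second-order equation}

In this section we attach to $h$ a cocycle that detects its invertibility and is monotone in the energy.

Multiplying $S$ and $Z$ by unimodular constants, we may assume $a,b>0$. Fix $\mu$, and then $\kappa>\mu$, so that
\begin{equation}\label{eq:const}
e^{\mu-2}=100\rho^2,\qquad\rho e^{-\kappa}\,(2\rho e^\mu+9\rho)\le\tfrac14 .
\end{equation}
In Sections 2--4 and Appendix A, $c$ and $C$ are positive constants depending only on $\rho$, and $\eta<1$ is sufficiently small in terms of $\rho$. Put
\[
h_0=h-W=aS+aS^{-1}+d_0,\qquad d_0=b(Z+Z^{-1})-E .
\]

\subsection{Removing the long-range terms}

\begin{lem}\label{l:prep}
There are holomorphic maps $Y_\pm:\cD\to\cA_{\mu,\kappa}$ with $\|Y_\pm-1\|_{\mu,\kappa}\le\eta$ such that
\begin{equation}\label{eq:J}
J:=Y_-hY_+=a_+(Z)S+d(Z)+S^{-1}a_-(Z)
\end{equation}
for some functions $a_\pm,d$ depending on $E$. Moreover $J(E)^*=J(\bar E)$ and $\|J-h_0\|_{\mu,\kappa}\le C\eta$.
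\end{lem}

\begin{proof}
All norms are $\|\cdot\|_{\mu,\kappa}$. Let $P_+$ and $P_-$ keep the terms $Z^mS^n$ with $n\ge2$ and $n\le-2$, respectively. We seek $Y_\pm=1+X_\pm$, where $X_\pm$ contains only terms with $\pm n\ge1$. We have
\[
Y_-hY_+=h_0+h_0X_++X_-h_0+\mathcal R,\qquad\mathcal R:=X_-h_0X_++Y_-WY_+ .
\]
The conditions $P_\pm(Y_-hY_+)=0$ are therefore equivalent to
\begin{equation}\label{eq:fix}
\begin{aligned}
X_+&=-a^{-1}S^{-1}P_+\big[(d_0+aS^{-1})X_++\mathcal R\big],\\
X_-&=-a^{-1}P_-\big[X_-(d_0+aS)+\mathcal R\big]S .
\end{aligned}
\end{equation}
The maps $f\mapsto S^{-1}P_+f$ and $f\mapsto(P_-f)S$ have norm $e^{-\kappa}$. Also $\|S^{-1}X_+\|\le\|X_+\|$, $\|X_-S\|\le\|X_-\|$ and $\|d_0\|\le2\rho e^\mu+8\rho$. By \eqref{eq:const}, the terms of \eqref{eq:fix} not involving $\mathcal R$ define a linear map of norm at most $1/4$, and $\rho e^{-\kappa}<1/40$.

On the ball $\|X_\pm\|\le\eta$ we have $\|\mathcal R\|\le C\eta^2+4\eta$, and $\mathcal R$ has Lipschitz constant at most $C\eta$. So the right side of \eqref{eq:fix} is a contraction of this ball. Its fixed point is a uniform limit of iterates and hence is holomorphic in $E$.

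Taking adjoints shows that $(X_-(E)^*,X_+(E)^*)$ solves the problem at $\bar E$. By uniqueness $Y_\pm(\bar E)=Y_\mp(E)^*$, so $J(E)^*=J(\bar E)$. The bound on $J-h_0$ follows from the expansion above.
\end{proof}

\subsection{The cocycle}

We regard $a_\pm$ and $d$ as functions of the phase $z$, through $Z=e(z)$. They are holomorphic for $|\Im z|<\mu/2\pi$ and $E\in\cD$, and there
\begin{equation}\label{eq:coef}
a_\pm=a+O(\eta),\qquad d=2b\cos2\pi z-E+O(\eta).
\end{equation}
Using principal square roots, define
\[
p=\sqrt{a_+a_-},\qquad g=\sqrt{a_-/a_+},\qquad A(z,E)=\begin{pmatrix}-d/p&-1/p\\ p&0\end{pmatrix}\in\mathrm{SL}(2,\C).
\]
Let $L(E,t)$ be the Lyapunov exponent of $A_t(\cdot,E)$, and put $L(E)=L(E,0)$.

Since $J(E)^*=J(\bar E)$, we have $A(\bar z,\bar E)=\overline{A(z,E)}$, and $|g|=1$ when $z$ and $E$ are real. In particular $L(E,t)$ is even in $t$ for real $E$. The function $\log g$ is periodic, holomorphic and $O(\eta)$. Hence
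\[
\delta(E):=\int_\T\log|g(\theta-it/2\pi,E)|\,d\theta
\]
is independent of $t$, is harmonic in $E$, is $O(\eta)$, and vanishes for real $E$. It follows that
\begin{equation}\label{eq:delta}
|\delta(E)|\le C\eta|\Im E|,\qquad|E|\le7\rho .
\end{equation}

\begin{lem}\label{l:dich}
Let $E\in\cD$, $|t|<\mu$ and $|s|\le\kappa$.
\begin{enumerate}
\item If $A_t(\cdot,E)$ is uniformly hyperbolic and $L(E,t)>|\delta(E)-s|$, then $\sigma_{t,s}(h(E))$ is invertible.
\item If $\sigma_{t,s}(h(E))$ is invertible and $L(E,t)\ge|\delta(E)-s|$, then $A_t(\cdot,E)$ is uniformly hyperbolic.
\end{enumerate}
In particular, a real $E\in\cD$ lies in $\Sigma$ if and only if $A_0(\cdot,E)$ is not uniformly hyperbolic.
\end{lem}

\begin{proof}
The elements $Y_\pm$ are invertible in $\cA_{\mu,\kappa}$, so we may replace $h$ by $J$. Fix $\theta\in\T$ and put $z_n=\theta+n\alpha-it/2\pi$. The operator $\mathcal J_\theta=\pi_\theta(\sigma_{t,s}J)$ acts by
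\[
(\mathcal J_\theta\psi)_n=e^sa_+(z_n)\psi_{n+1}+d(z_n)\psi_n+e^{-s}a_-(z_{n-1})\psi_{n-1}.
\]
Let $G_0=1$ and $G_{n+1}=e^{-s}g(z_n)G_n$. For $\psi_n=G_n\varphi_n$ we get
\begin{equation}\label{eq:sym}
G_n^{-1}(\mathcal J_\theta\psi)_n=p(z_n)\varphi_{n+1}+d(z_n)\varphi_n+p(z_{n-1})\varphi_{n-1}.
\end{equation}
The right side vanishes exactly when $A(z_n)$ maps $(\varphi_n,p(z_{n-1})\varphi_{n-1})$ to $(\varphi_{n+1},p(z_n)\varphi_n)$.

(1) Let $\varphi^\pm$ be the solutions decaying at $\pm\infty$, normalized to have Wronskian $1$. Then the kernel
\[
G_nG_l^{-1}\,\varphi^+_{\max(n,l)}\,\varphi^-_{\min(n,l)}
\]
formally inverts $\mathcal J_\theta$. The splitting is continuous and the rotation is uniquely ergodic. So for each $\epsilon>0$ the kernel is bounded by a constant times
\[
\exp\big(-(L(E,t)-|\delta(E)-s|-\epsilon)|n-l|\big).
\]
It therefore defines a bounded inverse.

(2) No $\mathcal J_\theta$ annihilates a nonzero bounded sequence. Indeed, such a sequence is either in $\ell^2$, or its normalized truncations form a Weyl sequence. Theorem \ref{t:SS} thus applies to the cocycle $e^{-s}gA$ at height $t$. The Lyapunov exponents of this cocycle are $\delta(E)-s\pm L(E,t)$. By hypothesis they are neither both positive nor both negative, so both subbundles have rank one. They form a dominated splitting for $A_t$, and $\det A_t=1$, so $A_t$ is uniformly hyperbolic.

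The last statement is the case $s=t=0$, since $\delta(E)=0$ for real $E$.
\end{proof}

\subsection{Monotonicity in the energy}

For $u,v\in\C^2$ put $\omega(u,v)=u_1v_2-u_2v_1$ and $\Omega(v)=\Im(v_1\bar v_2)$. The \emph{slope} of $v$ is $v_1/v_2$. Let $M(\theta,E)=A(\theta+\alpha,E)A(\theta,E)$. For real $\theta$ and $E$, the matrix $X=M^{-1}\partial_EM$ is real and traceless, so
\[
q(u,v):=\omega(Xu,v)
\]
is a real symmetric bilinear form. We write $q[v]=q(v,\bar v)$.

\begin{lem}\label{l:mono}
For real $\theta$ and $E\in[-6\rho,6\rho]$ we have $q[v]\ge c|v|^2$. There is $r=r(\rho)\in(0,1)$ such that the following hold for every nonreal $E$ in
\[
\cN:=\{|\Re E|<6\rho,\ |\Im E|<r\}.
\]
\begin{enumerate}
\item $A_0(\cdot,E)$ is uniformly hyperbolic. If $\Im E>0$, its unstable and stable slopes $m_+(\theta,E)$ and $m_-(\theta,E)$ satisfy $\pm m_\pm\in\HH$.
\item $L(E)>|\delta(E)|$.
\item $L(E,t)=L(E)$ for all $t$ near $0$.
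\end{enumerate}
\end{lem}

\begin{proof}
If $W=0$, then $A^{-1}\partial_EA=\left(\begin{smallmatrix}0&0\\-1&0\end{smallmatrix}\right)$, and so
\[
q[v]=|v_1|^2+|(A(\theta,E)v)_1|^2\ge c|v|^2 .
\]
By \eqref{eq:coef} and Cauchy's estimate, $W$ changes $q$ by $O(\eta)$. This proves the first claim.

For real $E$ the matrix $M(\theta,E)$ preserves $\Omega$, and $M(\theta,E+iy)=M(\theta,E)(1+iyX+O(y^2))$. Therefore
\begin{equation}\label{eq:Omega}
\Omega(M(\theta,E+iy)v)=\Omega(v)+y\,q[v]+O(y^2)|v|^2\ge\Omega(v)+cy|v|^2
\end{equation}
for $0<y<r$. So $M$ maps the cone $\{\Omega\ge0\}$ strictly into itself, and $M^{-1}$ does the same for $\{\Omega\le0\}$. This gives (1) for $\Im E>0$.

Since $|v|^2\ge2\Omega(v)$, iterating \eqref{eq:Omega} gives $L(E+iy)\ge cy$. With \eqref{eq:delta}, this proves (2).

The matrix $A$ acts on the section $(m_+,1)$ with multiplier $p\,m_+$. This function has winding number zero, so it has a periodic holomorphic logarithm near $\T$. The mean of $\log|p\,m_+|$ is then independent of the height, which is (3).

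The case $\Im E<0$ follows by complex conjugation.
\end{proof}

\section{Cosine-like structure and duality}

In this section we locate exactly the height at which hyperbolicity is lost. We then compare $h$ with its image under $\mathcal F$.

\subsection{A single corner}

\begin{prop}\label{p:profile}
There is a harmonic function $\chi$ on $\cD$ such that
\begin{equation}\label{eq:profile}
L(E,t)=\max\{L(E),\,t+\chi(E)\},\qquad E\in\cN,\quad0\le t<\mu .
\end{equation}
The function $w:=L-\chi$ is continuous on $\cN$ and satisfies $0\le w\le\mu-2$. Furthermore:
\begin{enumerate}
\item If $E\in\cN$ is nonreal, then $w(E)>0$. The cocycle $A_t(\cdot,E)$ is uniformly hyperbolic for $0\le t<w(E)$, but not for $t=w(E)$.
\item If $E\in\cN$ is real, then $E\notin\Sigma$ if and only if $L(E)>0$ and $w(E)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider first the heights $\mu-2\le t<\mu$, and put $z=\theta-it/2\pi$. By \eqref{eq:const} and \eqref{eq:coef},
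\[
|b\,e(z)|\ge100\rho,\qquad|d-b\,e(z)|\le10\rho,\qquad|p|\le2\rho .
\]
The matrix $A$ sends $(1,\xi)$ to $\nu\cdot(1,\xi')$, where
\[
\nu=-\frac{d+\xi}{p},\qquad\xi'=-\frac{p^2}{d+\xi}.
\]
The map $\xi\mapsto\xi'$ sends the disc $|\xi|\le\rho$ into $|\xi'|\le\rho/2$, and $|\nu|>1$ on this disc. So there is an invariant unstable section $(1,\xi(z,E))$, holomorphic in both variables.

Along this section, $\nu=-(b/p)e(z)(1+\epsilon)$ with $|\epsilon|<1/2$. Hence $\nu/e(z)$ has a periodic holomorphic logarithm. Averaging its real part gives $L(E,t)=t+\chi(E)$, with $\chi$ harmonic and independent of $t$.

Now let $E\in\cN$. The right derivative of $L(E,\cdot)$ at $0$ is nonnegative. For nonreal $E$ this is Lemma \ref{l:mono}(3), and for real $E$ it follows from evenness and convexity. By convexity and Theorem \ref{t:global}(1), the right derivative on $[0,\mu)$ is nondecreasing with values in $\{0,1\}$. This proves \eqref{eq:profile} and the bounds on $w$. Continuity is Theorem \ref{t:global}(3).

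For nonreal $E$, Lemma \ref{l:mono} gives $L(E)>0$ and $w(E)>0$. So (1) follows from \eqref{eq:profile} and Theorem \ref{t:global}(2). For real $E$, the even function $L(E,\cdot)$ is affine near $0$ exactly when $w(E)>0$. So (2) follows from Theorem \ref{t:global}(2) and Lemma \ref{l:dich}.
\end{proof}

\subsection{Exchanging the generators}

The family $\hat h=\mathcal F(h)$ satisfies the hypotheses of Theorem \ref{t:alg} with $a$ and $b$ exchanged, and it has the same set $\Sigma$. Everything above applies to $\hat h$. We mark the corresponding objects with hats.

Since $\|h(E)+E\|<5\rho$ in $\fA$, we have $\Sigma\subset(-5\rho,5\rho)\subset\cN$.

\begin{prop}\label{p:dual}
If $E\in\Sigma$, then $L(E)=0$ or $\hat L(E)=0$.
\end{prop}

\begin{proof}
Let $E'\in\cN$ be nonreal, and let
\[
0\le t<\min\{\mu,\ \hat L(E')-|\hat\delta(E')|\}.
\]
By Lemma \ref{l:mono}(1) and Lemma \ref{l:dich}(1), both applied to $\hat h$, the element $\sigma_{0,t}(\hat h(E'))$ is invertible. This element equals $\mathcal F(\sigma_{t,0}(h(E')))$, so $\sigma_{t,0}(h(E'))$ is invertible too.

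Since $L(E',t)\ge L(E')>|\delta(E')|$, Lemma \ref{l:dich}(2) shows that $A_t(\cdot,E')$ is uniformly hyperbolic. By Proposition \ref{p:profile}(1), $t\ne w(E')$. As $0<w(E')<\mu$, we conclude that
\[
w(E')\ge\hat L(E')-|\hat\delta(E')| .
\]
Letting $E'\to E$ gives $w(E)\ge\hat L(E)$. If $L(E)$ and $\hat L(E)$ were both positive, Proposition \ref{p:profile}(2) would give $E\notin\Sigma$.
\end{proof}

\section{Cantor spectrum in the rotation algebra}

For nonreal $E\in\cN$, let $\Pi(\theta,E)$ be the projection onto the unstable line along the stable line, and put
\[
Q(\theta,E)=\sgn(\Im E)\,\big(2\Pi(\theta,E)-1\big).
\]
The next lemma is a version of Kotani's theorem \cite{Ko,Si}, which was extended to monotone families in \cite{AK}. We prove it in Appendix A.

\begin{lem}\label{l:kotani}
Suppose $L=0$ on an open interval $I\subset\cN\cap\R$. Then each $E_0\in I$ is the center of a disc $D\subset\cN$ such that, for almost every $\theta$, the function $Q(\theta,\cdot)$ extends holomorphically to $D$. The extensions are bounded uniformly in $\theta$.
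\end{lem}

\subsection{The continuation goes too far}

\begin{prop}\label{p:key}
The function $L$ does not vanish identically on any open interval in $\cN\cap\R$.
\end{prop}

\begin{proof}
Suppose it does, and take $E_0$ and $D$ as in Lemma \ref{l:kotani}. The Fourier coefficients
\[
Q_m(E)=\int_\T Q(\theta,E)e(-m\theta)\,d\theta
\]
are holomorphic on $D$ and bounded uniformly in $m$. For $m\ge1$, the functions $u_m=m^{-1}\log\|Q_m\|$ are therefore subharmonic (or identically $-\infty$) and uniformly bounded above.

For nonreal $E$, Proposition \ref{p:profile}(1) shows that $Q(\cdot,E)$ is holomorphic at all heights $0\le t<w(E)$. Shifting the contour gives
\begin{equation}\label{eq:decay}
\limsup_{m\to\infty}u_m(E)\le-w(E),\qquad E\in D\setminus\R .
\end{equation}

Let $D'$ be a smaller concentric disc, and let $\mathcal P[f]$ denote the Poisson integral of $f|_{\partial D'}$. We have $u_m\le\mathcal P[u_m]$ in $D'$. The bound \eqref{eq:decay} holds at all but two points of $\partial D'$. Fatou's lemma therefore gives
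\begin{equation}\label{eq:decay2}
\limsup_{m\to\infty}u_m(E)\le-\mathcal P[w](E),\qquad E\in D'.
\end{equation}

Since $\chi$ is harmonic, $\mathcal P[w]-w=\mathcal P[L]-L$. This function is positive at $E_0$, because $L(E_0)=0$ while $L>0$ off the real axis. By continuity we can fix a nonreal $E\in D'$ and a number $w'$ with
\[
w(E)<w'<\min\{\mu,\ \mathcal P[w](E)\}.
\]

By \eqref{eq:decay2}, the series $\sum_mQ_m(E)e^{mt}e(m\theta)$ converges for $0<t<w'$. So $\Pi(\cdot,E)$ extends holomorphically to these heights. The identities
\[
\Pi^2=\Pi,\qquad\operatorname{tr}\Pi=1,\qquad A(z)\Pi(z)=\Pi(z+\alpha)A(z)
\]
persist by analytic continuation. By Lemma \ref{l:affine}, $L(E,t)$ is the absolute value of an affine function on $(0,w')$. It is constant for $0<t<w(E)$, so it is constant on all of $(0,w')$. But by \eqref{eq:profile} it has slope one on $(w(E),w')$, a contradiction.
\end{proof}

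\subsection{Proof of Theorem \ref{t:alg}}

The set $\Sigma$ is compact, because invertibility is an open condition and $\Sigma$ is a relatively closed subset of $\cD\cap\R$ contained in $(-5\rho,5\rho)$. It is nonempty, because the self-adjoint element $h(E)$ is positive definite at $E=-5\rho$ and negative definite at $E=5\rho$.

Suppose $\Sigma$ contains an open interval. By Proposition \ref{p:key} and continuity, $L>0$ on some open subinterval. By Proposition \ref{p:dual}, $\hat L$ vanishes there. This contradicts Proposition \ref{p:key} applied to $\hat h$.

Finally, suppose $E_0\in\Sigma$ is isolated. By Lemmas \ref{l:dich} and \ref{l:mono}, $A_0(\cdot,E)$ is uniformly hyperbolic for $E$ in a punctured complex disc about $E_0$. There $L$ and $w$ are harmonic, and they are positive by Proposition \ref{p:profile}. Both are continuous at $E_0$, so both are harmonic on the full disc. The mean value property gives $L(E_0)>0$ and $w(E_0)>0$. This contradicts Proposition \ref{p:profile}(2). \qed

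\section{The Landau Hamiltonian}

In this section we eliminate all Landau levels but one and check the hypotheses of Theorem \ref{t:alg}. Reductions of this type are classical \cite{HS1,DSS}. We include the argument because we need a specific exponentially weighted estimate for nonanalytic $V$.

\subsection{Guiding center coordinates}

Write $H_0=\mathsf p_1^2+\mathsf p_2^2$ as in \eqref{eq:H}, so that $[\mathsf p_1,\mathsf p_2]=iB$. Put
\[
\zeta=B^{-1}(-\mathsf p_2,\mathsf p_1),\qquad R=x-\zeta .
\]
The components of $R$ commute with those of $\zeta$, and $[\zeta_1,\zeta_2]=-[R_1,R_2]=i/B$. We may thus identify $L^2(\R^2)$ with $L^2(\R)\otimes L^2(\R)$, where $R$ acts on the first factor and $\zeta$ on the second. Then
\[
H_0=1\otimes H_{\rm osc},\qquad e^{ik\cdot x}=T(k)\otimes D(k),
\]
where $H_{\rm osc}=B^2|\zeta|^2$, $T(k)=e^{ik\cdot R}$ and $D(k)=e^{ik\cdot\zeta}$. With $k\wedge k'=\det(k,k')$, we have
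\begin{equation}\label{eq:weyl}
T(k)T(k')=e^{ik\wedge k'/B}T(k')T(k),\qquad D(k)D(k')=e^{-ik\wedge k'/B}D(k')D(k).
\end{equation}

Hence $S=T(k_1)$ and $Z=T(k_2)$ generate a representation of $\fA$, with
\[
\alpha=\frac{k_1\wedge k_2}{2\pi B}=\pm\frac1\Phi .
\]
We assume that $\Phi$ is irrational and identify $\fA$ with its image. Each $T(nk_1+mk_2)$ is a unimodular multiple of $Z^mS^n$.

Let $\phi$ be the normalized Hermite function with $H_{\rm osc}\phi=E_j\phi$. The standard formula for its expectation values is
\[
\gamma(k):=\langle\phi,D(k)\phi\rangle=e^{-|k|^2/4B}\mathcal L_j(|k|^2/2B).
\]

\subsection{Eliminating the other levels}

\begin{lem}\label{l:fesh}
Fix $j$, $\kappa$ and a compact set $\fB\subset(0,\infty)$. There is $C_1$ with the following property. If $B\in\fB$ and $\lambda|V|\le1/C_1$, then there is a holomorphic $\cA_{\kappa,\kappa}$-valued function $F_2$ near the disc $|E-E_j|\le B$ such that, on this disc,
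\[
F_2(E)^*=F_2(\bar E),\qquad\|F_2(E)\|_{\kappa,\kappa}\le C_1\lambda^2|V|^2 .
\]
A real $E$ in the disc belongs to $\spec(H)$ if and only if
\[
F(E):=E_j-E+\lambda\sum_k\gamma(k)v_kT(k)+F_2(E)
\]
is not invertible in $\fA$.
\end{lem}

\begin{proof}
Let $K(E)$ be the resolvent of $H_{\rm osc}$ on $\phi^\perp$, extended by zero on $\phi$. Then
\begin{equation}\label{eq:K}
K(E)=\frac1{2\pi i}\oint_{|z-E_j|=3B/2}(H_{\rm osc}-z)^{-1}\frac{dz}{z-E},
\end{equation}
and $\|K(E)\|\le1/B$ for $|E-E_j|\le B$.

If $\lambda|V|<B$, the compression of $H-E$ to $L^2(\R)\otimes\phi^\perp$ is invertible by a Neumann series. So $H-E$ is invertible exactly when its Schur complement on $L^2(\R)\otimes\phi$ is. That Schur complement is $F(E)$, where
\[
F_2(E)=\sum_{l\ge2}(-1)^{l-1}\lambda^l\sum_{k^1,\dots,k^l\in\Gamma^*}v_{k^1}\cdots v_{k^l}\;\beta(k^1,\dots,k^l)\;T(k^1)\cdots T(k^l)
\]
and
\[
\beta(k^1,\dots,k^l)=\langle\phi,D(k^1)K(E)D(k^2)\cdots K(E)D(k^l)\phi\rangle .
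\]
The symmetry $F_2(E)^*=F_2(\bar E)$ follows from the self-adjointness of $H$.

Choose $\xi$ so that $\kappa(|m|+|n|)\le\xi|nk_1+mk_2|$ for all $m,n$. It suffices to find $C_2$ such that
\begin{equation}\label{eq:beta}
|\beta(k^1,\dots,k^l)|\le C_2^l\,e^{-\xi|k|},\qquad k:=k^1+\dots+k^l,
\end{equation}
for $|E-E_j|\le5B/4$. Indeed, the $l$th term of $F_2$ then has norm at most $(C_2\lambda|V|)^l$ in $\cA_{\kappa,\kappa}$.

We prove \eqref{eq:beta} by the complex translation method of \cite{AC}. For $u\in\R^2$, the operator $H_u=D(u)H_{\rm osc}D(-u)$ differs from $H_{\rm osc}$ by a term linear in $\zeta$ and a constant, both polynomial in $u$. It therefore extends to an entire family on the domain of $H_{\rm osc}$, with compact resolvent, for $u\in\C^2$.

Adding a real vector to $u$ changes $H_u$ by a unitary equivalence. So the symmetric functions of any finite isolated group of eigenvalues are holomorphic in $u$ and constant in real directions, hence constant. For each $z$, the set $\{u:z\in\spec(H_u)\}$ is thus open as well as closed, and $\spec(H_u)=\spec(H_{\rm osc})$ for all $u$. By \eqref{eq:K}, the operator $K_u=D(u)K(E)D(-u)$ extends to an entire function of $u$. The vector $D(u)\phi$ is entire as well.

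For real $u$, the relation \eqref{eq:weyl} gives
\[
\beta(k^1,\dots,k^l)=e^{-iu\wedge k/B}\,\big\langle D(\bar u)\phi,\ D(k^1)K_uD(k^2)\cdots K_uD(k^l)D(u)\phi\big\rangle ,
\]
with the inner product antilinear in its first argument. The right side is entire in $u$, so the identity holds on $\C^2$.

Take $u=iu'$ with $u'$ real, $|u'|=\xi B$ and $u'\wedge k=-\xi B|k|$. The prefactor is then $e^{-\xi|k|}$. The operators $D(k^i)$ are unitary, and $K_u$, $D(u)\phi$ and $D(\bar u)\phi$ are bounded for $|u|=\xi B$. These bounds are uniform for $B\in\fB$, as one sees by rescaling $\zeta$ by $\sqrt B$. This proves \eqref{eq:beta}.
\end{proof}

\subsection{Proof of the Main Theorem}

Suppose that, for some $\rho\ge1$ and all $B\in\fB$, we can write
\begin{equation}\label{eq:first}
\sum_k\gamma(k)v_kT(k)=N\big(a'S+\bar a'S^{-1}+b'Z+\bar b'Z^{-1}+W_1\big).
\end{equation}
Here $N>0$ is to be bounded above and below on $\fB$, and we require
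\[
\rho^{-1}\le|a'|,|b'|\le\rho,\qquad\|W_1\|_{\kappa,\kappa}\le\eta/2,
\]
with $\kappa,\eta$ given by Theorem \ref{t:alg}. The element $W_1$ is self-adjoint because $V$ is real.

For small $\lambda$, Lemma \ref{l:fesh} gives $\|F_2\|_{\kappa,\kappa}\le\lambda N\eta/2$. Hence
\[
h(E):=(\lambda N)^{-1}F(E_j+\lambda NE),\qquad|E|<8\rho,
\]
satisfies the hypotheses of Theorem \ref{t:alg}. Moreover $\|F(E)-(E_j-E)\|<5\rho\lambda N$ in $\fA$, so $F(E)$ is invertible for real $E$ with $5\rho\lambda N\le|E-E_j|\le B$. It follows that
\[
\Sigma_j=E_j+\lambda N\,\Sigma,
\]
which is a Cantor set. It remains to verify \eqref{eq:first} in the two cases.

(1) Take $N=1$, $a'=a\gamma(k_1)/2$ and $b'=b\gamma(k_2)/2$. These coefficients are continuous and nonzero on $\fB$, which fixes $\rho$, and hence $\kappa$ and $\eta$. With $\xi$ as in the proof of Lemma \ref{l:fesh},
\[
\|W_1\|_{\kappa,\kappa}\le|V-V_0|\sup_{k,\ B\in\fB}|\gamma(k)|e^{\xi|k|}.
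\]
The supremum is finite because $\gamma$ has Gaussian decay. So the bound is at most $\eta/2$ when $\varepsilon_0$ is small.

(2) Subtracting a constant from $V$ only translates $\Sigma_j$ when $\lambda$ is small, so assume $v_0=0$. Put $\tau=|k_1|^2/2B$. For small $B$ we have $|\mathcal L_j(\tau)|\ge c_j\tau^j$, with $c_j>0$ depending only on $j$.

Take $N=|\gamma(k_1)|=|\gamma(k_2)|$. Then $|a'|=|v_{k_1}|$ and $|b'|=|v_{k_2}|$, so $\rho$, $\kappa$ and $\eta$ do not depend on $B$. Every other harmonic $k=nk_1+mk_2$ has $\ell:=m^2+n^2\ge2$ and $|k|^2/2B=\ell\tau$. Therefore
\[
\|W_1\|_{\kappa,\kappa}\le C_j|V|\,\sup_{\ell\ge2}\ \ell^j\,e^{\kappa\sqrt{2\ell}}\,e^{-(\ell-1)\tau/2}.
\]
The right side tends to zero as $B\to0$. This gives \eqref{eq:first} for $B\le B_0$. \qed

\appendix

\section{Continuation through an interval of zero exponent}

We prove Lemma \ref{l:kotani} by adapting the arguments of \cite{Ko,Si,AK}. We use the notation of Section 2.3. The cocycle $M$ lies over the rotation by $2\alpha$, and its Lyapunov exponent is $2L$.

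The function $L$ is continuous on $\cN$, harmonic for $\Im E>0$ and zero on $I$. By odd reflection, its restriction to the upper half extends harmonically across $I$. So for each $E\in I$,
\begin{equation}\label{eq:lim}
\frac{L(E+iy)}y\quad\text{and}\quad\partial_yL(E+iy)\quad\text{have the same finite limit as }y\downarrow0 .
\end{equation}
In Steps 1 and 2 we fix $E\in I$ and a small $y>0$, and $L$ stands for $L(E+iy)$.

\medskip\noindent\emph{Step 1: a lower bound for $L/y$.}
Taking a principal square root, write
\[
M(\theta,E+iy)=M(\theta,E)\,\mathsf C^2,\qquad\mathsf C^{\pm1}=1\pm\tfrac{iy}2X+O(y^2),\qquad\det\mathsf C=1 .
\]
As in \eqref{eq:Omega}, with $y'=y(1-Cy)$ we have
\begin{equation}\label{eq:half}
\Omega(\mathsf Cu)\ge\Omega(u)+\tfrac{y'}2q[u],\qquad\Omega(\mathsf C^{-1}u)\le\Omega(u)-\tfrac{y'}2q[u].
\end{equation}
Let $v_\pm=(m_\pm(\theta,E+iy),1)$ and $u_\pm=\mathsf Cv_\pm$. Then $\Omega(v_\pm)=\Omega(\mathsf C^{-1}u_\pm)$ and $\Omega(Mv_\pm)=\Omega(\mathsf Cu_\pm)$, and both have the sign $\pm$. By \eqref{eq:half}, so does $\Omega(u_\pm)$. Moreover
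\[
\pm\log\frac{\Omega(Mv_\pm)}{\Omega(v_\pm)}\ge\log\frac{1+x_\pm}{1-x_\pm}\ge2x_\pm,\qquad x_\pm:=\frac{y'q[u_\pm]}{2|\Omega(u_\pm)|}\in(0,1).
\]
By invariance of the two lines, the left side has integral $4L$ over $\T$.

Now rescale $u_\pm$ and $v_\pm$ so that $\Omega(u_\pm)=\pm1$, and put $\Sigma_q:=q[u_+]+q[u_-]$. Adding the two inequalities and using \eqref{eq:lim}, we obtain
\begin{equation}\label{eq:step1}
\int_\T\frac{\Sigma_q}4\,d\theta\le\frac{2L}y+O(y).
\end{equation}
In particular, $\int|u_\pm|^2\,d\theta$ stays bounded as $y\downarrow0$.

\medskip\noindent\emph{Step 2: an upper bound for $\partial_yL$.}
If $n_\pm$ are the slopes of $u_\pm$, then
\begin{equation}\label{eq:hyp}
|u_\pm|^2=\frac{1+|n_\pm|^2}{|\Im n_\pm|},\qquad|\omega(u_+,u_-)|^2=4+\frac{|n_+-\bar n_-|^2}{\Im n_+\,|\Im n_-|}\ge4 .
\end{equation}
Differentiate the invariance equation for $(m_+,1)$ in the energy and pair it with the stable line by $\omega$. The terms containing $\partial_Em_+$ form a coboundary, and we are left with
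\[
2\,\partial_yL=-\Im\int_\T\frac{\omega(M^{-1}\partial_EM\,v_+,\,v_-)}{\omega(v_+,v_-)}\,d\theta .
\]
The denominator equals $\omega(u_+,u_-)$. The numerator equals $q(u_+,u_-)+O(y)|u_+||u_-|$, and $|q(u_+,u_-)|\le\Sigma_q/2$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{eq:step2}
2\,\partial_yL\le\int_\T\frac{\Sigma_q}{2|\omega(u_+,u_-)|}\,d\theta+O(y).
\end{equation}

\medskip\noindent\emph{Step 3: boundary values.}
Combining \eqref{eq:lim}, \eqref{eq:step1} and \eqref{eq:step2}, we find that for every $E\in I$,
\begin{equation}\label{eq:step3}
\int_\T\Sigma_q\left(\frac14-\frac1{2|\omega(u_+,u_-)|}\right)d\theta\longrightarrow0\qquad(y\downarrow0).
\end{equation}
By \eqref{eq:hyp}, the integrand is nonnegative and $\Sigma_q\ge c$.

For each $\theta$, the functions $\pm m_\pm(\theta,\cdot)$ are holomorphic with values in $\HH$. So the limits $m_\pm(\theta,E+i0)$ exist for almost every $(\theta,E)\in\T\times I$. Since $\mathsf C\to1$, the slopes $n_\pm$ have the same limits. Fatou's lemma, applied to $\int|u_\pm|^2\,d\theta$, shows that these limits are almost everywhere finite and nonreal. Applied to \eqref{eq:step3}, it then gives
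\begin{equation}\label{eq:refl}
m_+(\theta,E+i0)=\overline{m_-(\theta,E+i0)}\qquad\text{for almost every }(\theta,E)\in\T\times I .
\end{equation}

\medskip\noindent\emph{Step 4: reflection.}
Fix $\theta$ such that \eqref{eq:refl} holds for almost every $E\in I$. Let $D_1\subset\cN$ be a disc centered at $E_0$ with $D_1\cap\R\subset I$.

The argument of $m_+-m_-$ is a bounded harmonic function with boundary value $\pi/2$ almost everywhere on $I$. So $m_+-m_-$ continues across $I$ by reflection, with purely imaginary values on $I$.

Since $0<\pm\Im m_\pm\le\Im(m_+-m_-)$, the harmonic function $\Im(m_++m_-)$ is locally bounded up to $I$. Its boundary value is zero almost everywhere. So $m_++m_-$ also continues across $I$, with real values on $I$.

It follows that $m_+$ extends to a holomorphic function $m$ on $D_1$, with
\[
m(\theta,E)=\overline{m_-(\theta,\bar E)}\qquad\text{for }\Im E<0 .
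\]
By the open mapping theorem, $m$ takes values in $\HH$. At a fixed point in the upper half of $D_1$, its value is continuous in $\theta$. By the Schwarz--Pick lemma, on a smaller concentric disc $D$ the values of $m$ lie in a compact subset of $\HH$ independent of $\theta$.

The matrix with eigenvalue $1$ on the line of slope $m(\theta,E)$ and eigenvalue $-1$ on the line of slope $\overline{m(\theta,\bar E)}$ is therefore holomorphic on $D$ and uniformly bounded. When $\Im E>0$, these two lines are the unstable and stable lines, in that order. When $\Im E<0$, the symmetry $A(\theta,\bar E)=\overline{A(\theta,E)}$ shows that the order is reversed. So this matrix extends $Q$. \qed

\section{Proof of Lemma \ref{l:affine}}

The strip modulo $\Z$ is an annulus, on which every holomorphic line bundle is trivial. Choose nowhere vanishing holomorphic sections of the range and the kernel of $\Pi$. They conjugate $A$ to a diagonal cocycle $\operatorname{diag}(\nu,\nu')$ with zero-free holomorphic entries.

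The mean of $\log|\nu|$ at height $t$ is an affine function $\ell(t)$. Since $\det A=1$, the product $\nu\nu'$ is a coboundary, so the mean of $\log|\nu'|$ is $-\ell(t)$. The ergodic theorem gives $L(A_t)=|\ell(t)|$. \qed

\begin{thebibliography}{99}

\bibitem{AC} J. Aguilar and J.-M. Combes. A class of analytic perturbations for one-body Schr\"odinger Hamiltonians. \emph{Commun. Math. Phys.} \textbf{22} (1971), 269--279.

\bibitem{Av} A. Avila. Global theory of one-frequency Schr\"odinger operators. \emph{Acta Math.} \textbf{215} (2015), 1--54.

\bibitem{AJ} A. Avila and S. Jitomirskaya. The Ten Martini Problem. \emph{Ann. of Math.} \textbf{170} (2009), 303--342.

\bibitem{AJS} A. Avila, S. Jitomirskaya, and C. Sadel. Complex one-frequency cocycles. \emph{J. Eur. Math. Soc.} \textbf{16} (2014), 1915--1935.

\bibitem{AK} A. Avila and R. Krikorian. Monotonic cocycles. \emph{Invent. Math.} \textbf{202} (2015), 271--331.

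\bibitem{Az} M. Ya. Azbel. Energy spectrum of a conduction electron in a magnetic field. \emph{Sov. Phys. JETP} \textbf{19} (1964), 634--645.

\bibitem{BHJ} S. Becker, R. Han, and S. Jitomirskaya. Cantor spectrum of graphene in magnetic fields. \emph{Invent. Math.} \textbf{218} (2019), 979--1041.

\bibitem{BJ} J. Bourgain and S. Jitomirskaya. Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential. \emph{J. Stat. Phys.} \textbf{108} (2002), 1203--1218.

\bibitem{CEY} M.-D. Choi, G. Elliott, and N. Yui. Gauss polynomials and the rotation algebra. \emph{Invent. Math.} \textbf{99} (1990), 225--246.

\bibitem{Da} K. Davidson. \emph{$C^*$-Algebras by Example}. Fields Institute Monographs 6, Amer. Math. Soc., 1996.

\bibitem{DSS} E. Dinaburg, Ya. Sinai, and A. Soshnikov. Splitting of the low Landau levels into a set of positive Lebesgue measure under small periodic perturbations. \emph{Commun. Math. Phys.} \textbf{189} (1997), 559--575.

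\bibitem{FV} Y. Forman and T. VandenBoom. Localization and Cantor spectrum for quasiperiodic discrete Schr\"odinger operators with asymmetric, smooth, cosine-like sampling functions. arXiv preprint, July 2021.

\bibitem{GJY} L. Ge, S. Jitomirskaya, and J. You. The Robust Ten Martini Problem. arXiv:2609.15812.

\bibitem{GJYZ} L. Ge, S. Jitomirskaya, J. You, and Q. Zhou. Multiplicative Jensen's formula and quantitative global theory of one-frequency Schr\"odinger operators. arXiv preprint, 2023.

\bibitem{GS} M. Goldstein and W. Schlag. On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations. \emph{Ann. of Math.} \textbf{173} (2011), 337--475.

\bibitem{Han} R. Han. Dry Ten Martini problem for the non-self-dual extended Harper's model. \emph{Trans. Amer. Math. Soc.} \textbf{370} (2018), 197--217.

\bibitem{HSY} R. Han, W. Schlag, and F. Yang. Cantor spectrum at a fixed Diophantine frequency. arXiv:2611.31904.

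\bibitem{HS1} B. Helffer and J. Sj\"ostrand. \'Equation de Schr\"odinger avec champ magn\'etique et \'equation de Harper. In \emph{Schr\"odinger Operators}, Lecture Notes in Physics 345, Springer, 1989, 118--197.

\bibitem{HS2} B. Helffer and J. Sj\"ostrand. Semi-classical analysis for Harper's equation III: Cantor structure of the spectrum. \emph{M\'em. Soc. Math. France} \textbf{39} (1989).

\bibitem{Ho} D. Hofstadter. Energy levels and wave functions of Bloch electrons in rational and irrational magnetic fields. \emph{Phys. Rev. B} \textbf{14} (1976), 2239--2249.

\bibitem{Ko} S. Kotani. Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators. In \emph{Stochastic Analysis}, North-Holland, 1984, 225--247.

\bibitem{La} Y. Last. Zero measure spectrum for the almost Mathieu operator. \emph{Commun. Math. Phys.} \textbf{164} (1994), 421--432.

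\bibitem{LWYZ} X. Li, Z. Wang, J. You, and Q. Zhou. Transfer operators, canonical center dynamics, and spectral applications for long-range operators. arXiv:2606.29154.

\bibitem{Pu} J. Puig. Cantor spectrum for the almost Mathieu operator. \emph{Commun. Math. Phys.} \textbf{244} (2004), 297--309.

\bibitem{SS} R. Sacker and G. Sell. Existence of dichotomies and invariant splittings for linear differential systems I. \emph{J. Differential Equations} \textbf{15} (1974), 429--458.

\bibitem{Si} B. Simon. Kotani theory for one dimensional stochastic Jacobi matrices. \emph{Commun. Math. Phys.} \textbf{89} (1983), 227--234.

\bibitem{WZ} Y. Wang and Z. Zhang. Cantor spectrum for a class of $C^2$ quasiperiodic Schr\"odinger cocycles. \emph{Int. Math. Res. Not.} (2017), 2300--2336.

\end{thebibliography}
\end{document}
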